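\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\title{Gauge theory on $\R^5$: instanton scattering, entire Yang--Mills\\ connections, and non-stationary blow-up loci}
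\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth $\SU(2)$ Yang--Mills connections on Euclidean $\R^5$ with linear energy growth. Their blow-down consists of the cone over a charge two instanton on $S^4$, together with energy concentrated on two rays that meet at an acute angle. It follows that in every dimension $n\geq5$, and for every compact gauge group with non-abelian Lie algebra, there is a bounded-energy sequence of \emph{smooth} Yang--Mills connections on the unit ball whose limit is not stationary and whose blow-up locus is not a stationary varifold. This settles a question going back to Tian. The solutions are modelled on a geodesic in the moduli space of charge two instantons, which we find by a cohomogeneity-one reduction.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

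Let $A_i$ be smooth Yang--Mills connections with bounded energy on a Riemannian $n$-manifold. By work of Uhlenbeck, Nakajima and Tian (see \cite{Tian}), a subsequence converges modulo gauge, away from a closed set of codimension four, to a Yang--Mills connection $A$, and
\[
|F_{A_i}|^2\,d\mathrm{vol}\ \rightharpoonup\ |F_A|^2\,d\mathrm{vol}+\theta\,\mathcal H^{n-4}|_S .
\]
The pair $(S,\theta)$ is the \emph{blow-up locus}. Tian proved that it is rectifiable, and Naber--Valtorta \cite{NV} proved that $\theta$ is a sum of bubble energies. For higher-dimensional instantons, such as Hermitian Yang--Mills connections and $\mathrm{Spin}(7)$-instantons, the blow-up locus is calibrated, and so minimal \cite{Tian}.

For general Yang--Mills connections there is only a conditional statement. A connection on a Euclidean domain is \emph{stationary} if
\begin{equation}\label{eq:stat}
\mathcal S_A(V):=\int |F_A|^2\dv V-2\sum_{a,b}\langle\iota_{\partial_a}F_A,\iota_{\partial_b}F_A\rangle\,\partial_aV_b
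\end{equation}
vanishes for all compactly supported vector fields $V$. Smooth Yang--Mills connections are stationary. Tian \cite[\S4.5]{Tian} showed that \emph{if} the limit $A$ is stationary, then $(S,\theta)$ is a stationary varifold. This leaves the following question.
\begin{quote}
Is a limit of smooth Yang--Mills connections always stationary? Is the blow-up locus always a stationary varifold?
\end{quote}
Rivi\`ere's survey \cite[\S VIII]{Riv} records the expectation that the answer is yes. Tian, as recalled in \cite{HLW}, doubted that the limit is always stationary.

The closest earlier result is due to Han--Li--Wen \cite{HLW}. Adapting an example of Ding--Li--Li \cite{DLL} for harmonic maps, they found stationary $\mathrm{SO}(15)$-connections on $B^5$ with a non-stationary weak limit. Each member of their sequence is a cone, singular at the origin, and they point out that the question for smooth sequences is not settled by their construction. The related harmonic map example of Li--Wang \cite{LW} also starts from a singular solution.

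\subsection{Main results}

We show that both parts of the question have a negative answer. Write points of $\R^5=\R\times\HH$ as $x=(z,y)$. The \emph{cone} over a connection on $S^4$ is its pullback to $\R^5-\{0\}$ by radial projection. We normalize the energy of a charge one instanton to be $8\pi^2$.

\begin{thm}\label{thm:main}
For every sufficiently small $\eps>0$ there is a smooth $\SU(2)$ Yang--Mills connection $\mathcal A$ on Euclidean $\R^5$, with $\sup_R R^{-1}\int_{B_R}|F_{\mathcal A}|^2<\infty$, that has the following properties. Let $\mathcal A_\lambda$ be its pullback by $x\mapsto\lambda x$, and let
\[
S=S_+\cup S_-,\qquad S_\pm=\{(z,\pm\eps z):z\geq0\}.
\]
\begin{enumerate}[(a)]
\item As $\lambda\to\infty$, the connections $\mathcal A_\lambda$ converge modulo gauge on $\R^5-S$ to the cone $C$ over an instanton on $S^4$ of energy $16\pi^2$, and
\[
|F_{\mathcal A_\lambda}|^2dx\rightharpoonup|F_C|^2dx+8\pi^2\,\mathcal H^1|_S .
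\]
\item Neither $C$ nor $S$ is stationary. For every compactly supported vector field $V$,
\[
\mathcal S_C(V)=-8\pi^2\int_S\dv_SV\,d\mathcal H^1=\frac{16\pi^2}{\sqrt{1+\eps^2}}\,\langle V(0),\partial_z\rangle .
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Let $n\geq5$, and let $G$ be a compact Lie group with non-abelian Lie algebra. There is a sequence of smooth Yang--Mills $G$-connections on the Euclidean ball $B^n$, with bounded energy, whose limit is not stationary and whose blow-up locus is not a stationary varifold.
\end{cor}

Both hypotheses are necessary, since limits are smooth when $n\leq4$ or the Lie algebra is abelian. Our examples live on Euclidean space and its balls. We do not construct one on a closed manifold.

The idea is to read $z$ as time and $\mathcal A$ as a slow motion of two instantons on $\R^4$. For $z\gg0$ they travel along $S_\pm$ with almost constant size, so that they become bubbles in the blow-down. Their encounter near $z=0$ makes them swell. For $z\ll0$ their size grows linearly, so that they survive in the blow-down as the cone $C$.

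To describe this motion explicitly we use a cohomogeneity-one reduction, as Alonso--Madnick--Windes \cite{AMW} do in a different setting. They obtain explicit $\Sp(2)$-instantons on a hyperk\"ahler manifold by using a cohomogeneity-one action to reduce to ODE's, and then examining the solutions at the singular orbit. Here we work on the product of $\HH$ with the moduli space of framed charge two instantons, and the connection is the universal one. On a symmetric locus this connection is explicit, and the parameter space is a cone over a cohomogeneity-one $3$-manifold. The instantons of size zero form a singular orbit, and everything depends on how long a geodesic leaving that orbit takes to return.

The passage from a geodesic to an exact solution is a gluing problem. The geodesic approximation is due to Manton \cite{Man}, and was justified for monopoles by Stuart \cite{Stu}. Allen--Smith \cite{AS} studied the scattering of two instantons numerically. Gluing constructions along smooth submanifolds of codimension four were carried out by Brendle \cite{Bre} and Walpuski \cite{Wal}, and we follow the same Lyapunov--Schmidt pattern. The additional task here is to control the solution for all $z$, while the blow-up locus bends and ends.

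The instantons and the geodesic are described in \S\ref{sec:family}, and the approximate solutions in \S\ref{sec:approx}. In \S\ref{sec:linear} we reduce the Yang--Mills equation to an equation for a path, which we solve in \S\ref{sec:reduced}. The blow-down is computed in \S\ref{sec:blowdown}.

\medskip\noindent\textbf{Conventions.} We write $r=|x|$, $\jb t=\sqrt{1+t^2}$ and $t_\pm=\max(\pm t,0)$. We fix a smooth $\chi\colon\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Unless stated otherwise, constants in $\lesssim$ and $O(\cdot)$ depend only on $\chi$ and on the geodesic of Proposition \ref{prop:geodesic}.

\section{A family of charge two instantons}\label{sec:family}

This section contains the finite-dimensional part of the argument. We define the family in \S\ref{sub:ADHM}, estimate it in \S\ref{sub:est}, and find the geodesic in \S\ref{sub:geod}.

\subsection{Invariant ADHM data}\label{sub:ADHM}

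An \emph{ADHM matrix} of charge $k$ is a quaternionic matrix $\Delta(y)=\binom{l}{M-y}$, where $l$ is a row of length $k$ and $M$ is symmetric, such that $\Delta^*\Delta$ is real and invertible for all $y\in\HH$. We use the following standard facts \cite{ADHM,Osb,Mac,DHKM}.

\begin{prop}[ADHM construction]\label{prop:ADHM}
For a suitable orientation of $\HH$, the connection $A$ induced on $\ker\Delta^*\subset\HH^{k+1}$ by orthogonal projection is an anti-self-dual instanton of charge $k$. Let $D=d_A^*\oplus\sqrt2\,d_A^+$.
\begin{enumerate}[(a)]
\item The $L^2$ kernel of $D$ is isomorphic to the space of variations $\dot\Delta=(\dot l,\dot M)$ for which $\dot M$ and $\Delta^*\dot\Delta$ are symmetric. The isomorphism contracts $\dot\Delta$ with the curvature of the projected connection over the space of all injective matrices.
\item The squared $L^2$ norm of this element is a universal multiple of $2|\dot l|^2+|\dot M|^2$.
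\end{enumerate}
\end{prop}

Let $\cU=\{m=(X,\rho)\in\C^2:0<|\rho|<|X|/10\}$. For $m\in\cU$, set $\sigma=\rho^2/(2X)$ and
\begin{equation}\label{eq:Delta}
\Delta(m,y)=\begin{pmatrix}\rho&j\rho\\X-y&-j\sigma\\-j\sigma&-X-y\end{pmatrix}.
\end{equation}
The off-diagonal entry of $\Delta^*\Delta$ is $j(\rho^2-2X\sigma)+2\,\mathrm{Re}(\bar yj\sigma)$, which is real, and $\Delta^*\Delta\geq|\rho|^2$. So this is an ADHM matrix. Let $\bA$ be the projected connection on $\ker\Delta^*\to\cU\times\HH$, with curvature $\bF$. Let $A_m$ be its restriction to $\{m\}\times\HH$, and put
\[
\psi_m(\xi)=\iota_\xi\bF|_{\{m\}\times\HH},\qquad\xi\in\C^2 .
\]
The column $(\rho,X-y)^T$ defines charge one analogues $\bA^1$, $A^1_m$ and $\psi^1_m$.

With $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, we have
\[
i\Delta(y)i^{-1}=\diag(1,1,-1)\,\Delta(iyi^{-1})\diag(1,-1),\qquad\Delta(y)J=\diag(j,-J)\,\Delta(-y).
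\]
Thus $\diag(i,i,-i)$ and $\diag(j,-J)$ lift the maps $y\mapsto iyi^{-1}$ and $y\mapsto-y$ to symmetries of $\bA$. They generate a quaternion group of order eight, and \emph{invariant} will refer to this group. For $A_m^1$ it will refer to the first generator alone.

\begin{lem}[Invariant zero modes]\label{lem:modes}${}$
\begin{enumerate}[(a)]
\item The maps $\psi_m$ and $\psi^1_m$ are isomorphisms from $\C^2$ onto the invariant parts of the $L^2$ kernels of $D$ at $A_m$ and $A_m^1$.
\item The resulting $L^2$ metrics $g$ and $g^1$ on $\cU$ are constant multiples of $|dX|^2+2|d\rho|^2+|d\sigma|^2$ and $|dX|^2+2|d\rho|^2$.
\item Let $\Gamma$ denote the Christoffel symbols of $g$. For constant $u,\xi\in\C^2$,
\[
\langle\nabla_u\psi(u),\psi(\xi)\rangle_{L^2}=g(\Gamma_m(u,u),\xi),\qquad\Gamma_m(m,\cdot)=0,\qquad|\partial^a\Gamma_m|\lesssim|X|^{-1-a}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
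An invariant variation has the shape of $\Delta(m,0)$, with independent entries $\dot X,\dot\rho,\dot\sigma\in\C$. The matrix $\Delta^*\dot\Delta$ is symmetric exactly when $\rho\dot\rho=X\dot\sigma+\sigma\dot X$. In charge one, invariance means $\dot X,\dot\rho\in\C$. So (a) and (b) follow from Proposition \ref{prop:ADHM}.

By the Bianchi identity, $\nabla_u\psi(\xi)-\nabla_\xi\psi(u)=\pm d_{A_m}\bF(u,\xi)$. This is orthogonal to $\psi(u)$, since $\psi(u)=O(|y|^{-3})$ is coclosed and $\bF(u,\xi)=O(|y|^{-2})$. Hence the first expression in (c) equals $\partial_ug(u,\xi)-\frac12\partial_\xi g(u,u)$, as required. The metric is induced from a cone in $\C^3$, so the position field has covariant derivative equal to the identity. This says $\Gamma_m(m,\cdot)=0$. Finally, the coefficients of $g$ are homogeneous of degree zero and smooth across $\rho=0$.
\end{proof}

\subsection{Estimates for the universal connection}\label{sub:est}

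The natural length scale at $(m,y)$ is
\[
\ell=|\rho|+\min_\pm|y\mp X| .
\]
We treat $\ell\,\partial_y$, $\min(\ell,|X|)\,\partial_X$ and $|\rho|\,\partial_\rho$ as having \emph{scaled length} one. A tensor is $O_*(h)$ if it and each of its derivatives are $O(h)$ on such vectors.

\begin{lem}\label{lem:est}${}$
\begin{enumerate}[(a)]
\item Where $\ell\geq4|\rho|$, there is a unique unit section $N=(N_0,N_1,N_2)$ of $\ker\Delta^*$ with $N_0>0$. In this \emph{framed gauge}, the connection form and $1-N_0$ are $O_*(|\rho|^2/\ell^2)$.
\item The projection onto $\ker\Delta^*$ is $O_*(1)$, and $\bF=O_*(|\rho|^2/\ell^2)$. In particular $|\psi(\xi)|\lesssim|\xi||\rho|\ell^{-3}$ and $|\nabla_u\psi(\xi)|\lesssim|u||\xi|\ell^{-3}$.
\item Where $|y-X|\leq|X|/2$, the bounds in (b) hold for $\bA^1$, and the bundles can be identified so that $\bA-\bA^1=O_*(|\rho|^2/|X|^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
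For (a), we have $N=(1,U)/\sqrt{1+|U|^2}$, where $U=-((M-y)^*)^{-1}l^*=O_*(|\rho|/\ell)$. The connection form is $\mathrm{Im}(U^*dU)/(1+|U|^2)$.

The least singular value of $\Delta$ is $\gtrsim\ell$, and $d\Delta=O_*(\ell)$. This bounds the projection, and so bounds $\bF$ where $\ell\leq4|\rho|$. Elsewhere use (a).

For (c), the second of the equations $\Delta^*N=0$ expresses $N_2$ in terms of $N_0,N_1$ with coefficients $O_*(|\rho|/|X|)$. The first equation, divided by $\ell$, then becomes the charge one equation with its coefficients perturbed by $O_*(|\rho|^2/|X|^2)$. So $(N_0,N_1)$ differs by this amount from its normalized projection to the charge one bundle. The term $\bar N_2\,dN_2$ in the connection form has the same order.
\end{proof}

\subsection{The cohomogeneity-one structure and the geodesic}\label{sub:geod}

Up to scale, $(\cU,g)$ is an open subset of the cone $\{\rho^2=2X\sigma\}\subset\C^3$ with the metric $|dX|^2+2|d\rho|^2+|d\sigma|^2$. The torus action
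\[
(X,\rho,\sigma)\mapsto(aX,\,ab\rho,\,ab^2\sigma),\qquad|a|=|b|=1,
\]
has cohomogeneity one on the link. Its orbits are labelled by $s=|\sigma/X|$. The $b$-circle collapses at the singular orbit $s=0$, where the instantons have size zero. Let $e=(1,0)\in\C^2$.

\begin{prop}[A scattering geodesic]\label{prop:geodesic}
There is a geodesic $\gamma=(X_\gamma,\rho_\gamma)\colon\R\to\cU$ such that $|\rho_\gamma|\leq|X_\gamma|/20$, $\frac12\jb t\leq|X_\gamma|\leq\jb t$, the functions $\gamma'$ and $\gamma-t\gamma'$ are bounded, and:
\begin{enumerate}[(a)]
\item as $t\to+\infty$, we have $\gamma'=e+O(t^{-2})$, and $\rho_\gamma$ has a non-zero limit;
\item as $t\to-\infty$, the quotient $\gamma/|t|$ converges to a point of $\cU$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $q=1+4s+s^2$. On the link, $(|X|,\sqrt2|\rho|,|\sigma|)=(1,2\sqrt s,s)/\sqrt q$. The Killing fields of the two circles satisfy
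\[
|K_a|^2=1,\qquad\langle K_a,K_b\rangle=(4s+2s^2)/q,\qquad|K_b|^2=(4s+4s^2)/q .
\]
So, with $\varphi=\arg X$, the quotient of the link by the $b$-circle has metric
\[
\frac{1+s+s^2}{sq^2}\,ds^2+\frac{1+s+s^2}{(1+s)q}\,d\varphi^2=\kappa^2d\theta^2+\cos^2\theta\,d\varphi^2,
\]
where
\[
\tan^2\theta=\frac{s(2+s)^2}{1+s+s^2},\qquad\kappa=\frac{2+4s+4s^2+2s^3}{2+3s+s^3}.
\]
Note that $\kappa>1$ for $s>0$.

Fix a small $\alpha>0$. Let $\beta$ be the unit speed geodesic in the link with $\beta(0)=(1,0,0)$ and $\beta'(0)=(i\cos\alpha,\frac1{\sqrt2}\sin\alpha,0)$. The conserved quantities are $\langle\beta',K_b\rangle=0$ and $\langle\beta',K_a\rangle=\cos\alpha$. Hence, while $s>0$, the curve $\beta$ projects to a geodesic in the quotient with $\kappa^2\theta'^2=1-\cos^2\alpha/\cos^2\theta$. Thus $\theta$ increases to $\alpha$, and first returns to zero at time
\[
2\int_0^\alpha\frac{\kappa\,d\theta}{\sqrt{1-\cos^2\alpha/\cos^2\theta}}>2\int_0^\alpha\frac{d\theta}{\sqrt{1-\cos^2\alpha/\cos^2\theta}}=\pi .
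\]
Therefore $\rho\neq0$ along $\beta((0,\pi])$, and $|\rho/X|^2=2s$ is small there.

Now $\gamma(t)=\jb t\,\beta(\operatorname{arccot}t)$, with $\operatorname{arccot}t\in(0,\pi)$, is a geodesic of the cone. Its properties follow from the Taylor expansions of $\beta$ at $0$ and $\pi$.
\end{proof}

\section{Approximate solutions on $\R^5$}\label{sec:approx}

We now attach a connection on $\R^5$ to each path near $\gamma$. The paths are specified in \S\ref{sub:paths}, the connection is defined in \S\ref{sub:ansatz}, and its error is estimated in \S\ref{sub:error}.

\subsection{Admissible paths}\label{sub:paths}

The field of the cone acts on the two small instantons, and can make their size drift by a small power of $t$. The class of paths has to allow for this.

\begin{setup}\label{setup}
We choose, in this order, $\delta>0$ small, $\eta>0$ small, $T$ large and $\eps>0$ small. Let $\cP$ be the set of $C^{1,1}_{\mathrm{loc}}$ paths $m=(X,\rho)\colon\R\to\C^2$ with $m(T)=\gamma(T)$ that satisfy the following conditions.
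\begin{enumerate}[(P1)]
\item For $t\leq T$,
\[
\jb{t_+}|m'-\gamma'|+\jb{t_-}^{-1/4}|(m-\gamma)-t(m'-\gamma')|\leq\delta,\qquad|m''|\leq\frac1{\eps\jb t}.
\]
\item For $t\geq T$, we have $m'=e+|\rho|\,p/t$, where $|p|\leq\eta$ and $|p'|\leq1$.
\end{enumerate}
\end{setup}

The set $\cP$ contains $\gamma$. The map $m\mapsto(m|_{(-\infty,T]},p)$ identifies it with a compact convex subset of $C^1_{\mathrm{loc}}\times C^0_{\mathrm{loc}}$. Here the matching condition at $T$ is affine because $\rho(T)$ is fixed.

For $t\leq T$ we have $|m-\gamma|\lesssim\delta|\rho_\gamma|$, and for $t\geq T$ we have $|\rho'|\leq\eta|\rho|/t$. So each $m\in\cP$ takes values in $\cU$, with $|X|\approx\jb t$ and $\eps^2|\rho||m''|\lesssim\eps$. Moreover,
\begin{equation}\label{eq:plus}
\jb t^{-\eta}\lesssim|\rho|\lesssim\jb t^{\eta},\qquad|X-t|\lesssim\jb t^\eta,\qquad|m'-e|\lesssim|\rho|/\jb t\qquad(t\geq0).
\end{equation}
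Since $(m/t)'=-(m-tm')/t^2$, the limit $v=\lim_{t\to-\infty}m/|t|$ exists. It lies in a fixed compact subset of $\cU$, depends continuously on $m$, and satisfies
\begin{equation}\label{eq:minus}
\big|m/|t|-v\big|+|m'+v|\lesssim|t|^{-3/4}\qquad(t\leq-1).
\end{equation}

\subsection{The connection attached to a path}\label{sub:ansatz}

Put $\tau=\eps z$. The first approximation is the pullback $B_0$ of $\bA$ by $(z,y)\mapsto(m(\tau),y)$. Its error does not decay, so we modify it to match exact solutions at infinity.

\medskip\noindent\textbf{Coordinates.} Fix a small $c>0$ depending only on $\gamma$, and set
\[
\cW=\{\eps|y|<2c\jb\tau\},\qquad\chi_\cW=\chi\big(\eps|y|/(c\jb\tau)\big).
\]
Let $\nu=\sqrt{1+\eps^2}$ and $y_0=\mathrm{Re}\,y$. Let $\chi_\pm=(1-\chi(\tau))\,\chi(4|y\mp\tau|/\tau)$, which is understood to vanish for $\tau\leq1$. On $\cW$, define
\begin{align*}
t&=\tau-(1-\chi(-\tau))\frac{\eps(r+z)}2+\sum_\pm\chi_\pm\Big(\frac{\tau\pm\eps^2y_0}\nu-\tau\Big),&
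Y&=y+(\nu-1)y_0\sum_\pm\chi_\pm ,
\end{align*}
and $\zeta=t/\eps$. Then $(\zeta,Y)$ are coordinates on $\cW$, whose differential is close to that of $(z,y)$. They have two useful properties:
\begin{itemize}
\item For $\tau\leq-2$, we have $t=-\eps(r-z)/2$ and $Y=y$.
\item For $\tau\geq2$ and $|y\mp\tau|\leq\tau/4$, the pair $(\zeta,Y\mp t)$ is a system of Euclidean coordinates with axis $S_\pm$.
\end{itemize}
Let $B$ be the pullback of $\bA$ to $\cW$ by $x\mapsto(m(t),Y)$. We pull back $\rho$, $\ell$ and $\psi$ in the same way. Outside $\cW$ we put $\ell=r$ and $\rho=0$. A form on $\R^5$ is $O_\ell(h)$ if its derivatives of order $a\leq2$ are $O(h\ell^{-a})$.

\medskip\noindent\textbf{The cone.} Let $C_v$ be the pullback of $A_v$ by $x\mapsto2y/(\eps(r-z))$. This map is radial projection to $S^4$ followed by a stereographic projection. Hence $C_v$ is the cone over an instanton on $S^4$, and is Yang--Mills on $\R^5-\{0\}$. Since \eqref{eq:Delta} is homogeneous,
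\begin{equation}\label{eq:exact}
m(t)=|t|v\quad\Longrightarrow\quad B=C_v\ \text{ for }\tau\leq-2 .
\end{equation}
In the framed gauge, $U$ is a smooth function of $\eps\bar y/(r+z)$ that vanishes at zero. So, where $r+z\gtrsim r$,
\[
|C_v|\lesssim\eps^2|y|r^{-2},\qquad|\nabla^aC_v|\lesssim\eps^2r^{-1-a}.
\]
For $z>0$ and $\omega=y/\tau$ bounded, $C_v$ is a $1$-form in $\omega$ that is $O(\eps^4)$ with all derivatives. Let $c_\pm\colon\HH\to\mathrm{Im}\,\HH$ be its values at $\omega=\pm1$. We apply the gauge transformation $\exp\big(-\sum_\pm\chi(4|\omega\mp1|)\,c_\pm(\omega\mp1)\big)$, and keep the name $C_v$. The connection form now vanishes along $S$. By \eqref{eq:plus},
\begin{equation}\label{eq:Cv}
C_v=O_\ell(h_0),\qquad h_0:=\eps^4(\ell+t^\eta)t^{-2},\qquad\text{on }\cW\cap\{\tau\geq2\}.
\end{equation}
Note that $\ell h_0\lesssim\eps^2$.

\begin{defn}\label{def:A}
Let $\chi_\infty=1-\chi(\eps r/3)$, which vanishes on $\cW\cap\{|\tau|\leq2\}$. On $\cW$, define an adjoint-valued $1$-form $a_0$ by $a_0=0$ for $z\leq0$, and by $a_0=\chi_\infty\bar N_0C_vN_0$ for $z>0$, in the gauge given by any local unit section $N$. Set
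\[
A=\chi_\cW(B+a_0)+(1-\chi_\cW)\chi_\infty C_v ,
\]
where the framed gauge is used on $\{\chi_\cW\neq1\}$.
\end{defn}

This is an invariant, locally Lipschitz connection on $\R^5$. By Lemma \ref{lem:est} and the bounds above,
\begin{equation}\label{eq:F}
\ell^2|F_A|\lesssim|\rho|^2\ell^{-2}+\eps^2 .
\end{equation}
Also, on each ball whose radius is a small multiple of $\ell$, there is a gauge in which $\ell|A|+\ell^2|\nabla A|\lesssim1$.

\subsection{The error}\label{sub:error}

Let $w=\ell^{-1/4}\jb{\eps r}^{-3/2}$. For adjoint-valued $1$-forms $b,f$ and for $k\colon\R\to\C^2$, put
\[
\|b\|=\sup\frac{|b|+\ell|\nabla_Ab|}w,\qquad\|f\|_*=\sup\frac{\ell^2|f|}w,\qquad\|k\|=\sup|\rho|^{1/4}\jb t^{3/2}|k| .
\]
On $\cW$ we have $\jb{\eps r}\approx\jb t$, and everywhere $\ell\lesssim\jb{\eps r}/\eps$.

For fixed $v$, Definition \ref{def:A} describes a connection in the variables $(x,m)$, with curvature $\bF'$ say, and $A$ is its pullback by $x\mapsto(x,m(t(x)))$. Thus $F_A$ involves only $m$ and $m'$, and
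\begin{equation}\label{eq:split}
d_A^*F_A=f_m-\eps^2Z(m''),\qquad Z(\xi):=\iota_{\nabla\zeta}(d\zeta\wedge\iota_\xi\bF').
\end{equation}
Here $f_m(x)$ is the error at $x$ of the \emph{affine} path with the same value and derivative as $m$ at $t(x)$. Lemma \ref{lem:est} and \eqref{eq:Cv} give
\begin{equation}\label{eq:Z}
|Z(\xi)|\lesssim|\xi||\rho|\ell^{-3},\qquad\text{so that}\qquad\|Z(k)\|_*\lesssim\|k\|.
\end{equation}
Where $\chi_\cW=1$, we have $Z(\xi)=\iota_{\nabla\zeta}(d\zeta\wedge\psi(\xi))$, up to a term $O(|\xi||\rho|\ell^{-2}h_0)$ on the support of $a_0$.

\begin{prop}[Error estimate]\label{prop:error}
For all $m\in\cP$, we have $\|f_m\|_*\lesssim\eps^2$.
\end{prop}

\begin{proof}
We work near a given point and take $m$ to be affine.

\emph{Step 1: the connection $B$.} We claim that on $\cW$,
\begin{equation}\label{eq:B}
|d_B^*F_B|\lesssim\eps^2|\rho|^2\jb t^{-2}\ell^{-3}.
\end{equation}
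Suppose first that $\ell\gtrsim\jb t$. Then $m'$ has scaled length $O(1/\jb t)$. Each $A_m$ is Yang--Mills and $\psi(m')$ is coclosed, so
\begin{equation}\label{eq:B0}
d_{B_0}^*F_{B_0}=-\eps^2\nabla_{m'}\psi(m'),
\end{equation}
which obeys the required bound. The displacement from $(m(\tau),y)$ to $(m(t),Y)$ has scaled length $O_\ell(\eps^2\ell^2\jb t^{-2})$. Identify the two pulled-back bundles by parallel transport along it. Then $B-B_0$ is an integral of $\bF$ contracted with the displacement, so
\begin{equation}\label{eq:BB0}
B-B_0=O_\ell\big(\eps^2|\rho|^2\jb t^{-2}\ell^{-1}\big).
\end{equation}
This proves \eqref{eq:B} in the first case.

In the remaining case $\tau$ is large and, by symmetry, we may assume that $|y-\tau|\leq\tau/4$. Use the Euclidean coordinates $(\zeta,Y-t)$. On each slice $\{\zeta=\text{const}\}$, the connection $B$ is an instanton. The restriction $\mathcal E$ of $\iota_{(m',1)}\bF$ to the slice is coclosed, being the sum of $\psi(m')$ and a translation mode. Hence, whether or not $m$ is affine,
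\begin{equation}\label{eq:E}
d_B^*F_B=-\eps^2\nabla_t\mathcal E .
\end{equation}
Now apply Lemma \ref{lem:est}(c). The connection $\bA^1$ is unchanged when $X$ and $y$ are translated together, so its contribution is $O(\eps^2|m'-e|^2\ell^{-3})$. The vector $(m',1)$ has scaled length $O(1/\ell)$, so $\bA-\bA^1$ contributes $O(\eps^2|\rho|^2t^{-2}\ell^{-3})$. By \eqref{eq:plus}, this proves \eqref{eq:B}.

For $\tau\geq-2$, the right side of \eqref{eq:B} is $O(\eps^2w\ell^{-2})$.

\emph{Step 2: the conical end.} For $\tau\leq-2$ we have $|\rho|\approx|t|$, and the argument of Step 1 also bounds the derivative of $d_B^*F_B$ with respect to $m'$. By \eqref{eq:exact}, the error vanishes when $m'=m/t$. So \eqref{eq:minus} gives $|d_B^*F_B|\lesssim\eps^2|t|^{-3/4}\ell^{-3}$. This is $O(\eps^2w\ell^{-2})$ because $\ell\gtrsim|t|$.

\emph{Step 3: the term $a_0$, where $\chi_\cW=1$.} Since $a_0=O_\ell(h_0)$, it changes the error by $O(h_0\ell^{-2})$. This is enough where $\eps r\leq6$, since there $h_0\ell^{-2}\lesssim\eps^2\ell^{-3}$.

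Where $\eps r\geq6$, the change is $O(|\rho|^2h_0\ell^{-4})$. For $\ell\leq4|\rho|$ this is the preceding bound. For $\ell\geq4|\rho|$, write $A=B+C_v+(N_0^2-1)C_v$ in the framed gauge, and use Lemma \ref{lem:est}(a) and the Yang--Mills equation for $C_v$. For small $\eta$, this change is $O(\eps^4w\ell^{-2})$.

\emph{Step 4: the region $\chi_\cW\neq1$.} Here $\ell\approx r\gtrsim1/\eps$. If $\eps r\leq6$, then $A=O_\ell(\eps^2/r)$. If $\eps r\geq6$, then
\[
A-C_v=O_\ell\big(\eps^2\jb{\eps r}^{-3/4}/r\big),
\]
by \eqref{eq:minus} and \eqref{eq:exact} for $z<0$, and by Lemma \ref{lem:est}(a) for $z>0$. In both cases the error is $O(\eps^2\jb{\eps r}^{-3/4}r^{-3})=O(\eps^{11/4}w\ell^{-2})$.
\end{proof}

\section{Reduction to an equation for the path}\label{sec:linear}

In this section we solve the Yang--Mills equation up to a term of the form $Z(k)$. For an adjoint-valued $1$-form $b$, write
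\begin{equation}\label{eq:expand}
d_{A+b}^*F_{A+b}+d_{A+b}d_A^*b=d_A^*F_A+Lb+Q(b).
\end{equation}
The operator $L$ is the sum of $\nabla_A^*\nabla_A$ and a symmetric zeroth order term that is linear in $F_A$. The remainder $Q(b)$ is a sum of terms of the forms $b*\nabla_Ab$ and $b*b*b$. After two preliminary lemmas in \S\ref{sub:two}, we invert $L$ in \S\ref{sub:inv} and treat $Q$ in \S\ref{sub:nonlin}.

\subsection{Preliminaries}\label{sub:two}

\begin{lem}[Liouville theorem]\label{lem:Liouville}
Let $L$ be the operator above for the pullback of $A_m$ to $\R\times\HH$. Let $\vartheta\geq0$ be a non-zero smooth function on $\HH$ with compact support. Suppose that $b$ is invariant, that $k$ is bounded, and that
\[
Lb=\psi(k(z)),\qquad|b|+|\nabla b|\lesssim(1+|y|)^{-1/4},\qquad\int_{\{z\}\times\HH}\vartheta\,\langle b,\psi(\xi)\rangle=0\quad\text{for all }z,\xi .
\]
Then $b=0$. The same holds with $A^1_m$ and $\psi^1$.
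\end{lem}

\begin{proof}
Write $b=b_0\,dz+b_1$. The Weitzenb\"ock formulas for an instanton on flat $\R^4$ give $Lb_1=(-\partial_z^2+D^*D)b_1$ and $DD^*=\nabla^*\nabla$. Since $D\psi=0$, both $b_0$ and $Db_1$ are annihilated by the five-dimensional operator $\nabla^*\nabla$. Their norms are therefore subharmonic. Taking suprema over $z$ gives subharmonic functions on $\HH$ that tend to zero at infinity. So $b_0=0$ and $Db_1=0$.

Now $D$ is a twisted Dirac operator. By conformal invariance, $b_1(z,\cdot)$ defines a harmonic spinor on $S^4-\{\infty\}$ of size $O(\mathrm{dist}^{-11/4})$. The singularity is removable because $11/4<3$. Hence $b_1(z,\cdot)=O(|y|^{-3})$, and Lemma \ref{lem:modes} gives $b_1(z,\cdot)=\psi(\xi)$ for some $\xi$. The orthogonality condition and unique continuation force $\xi=0$.
\end{proof}

\begin{lem}[Potential estimate]\label{lem:Newton}
We have $\int_{\R^5}|x-x'|^{-3}(w\ell^{-2})(x')\,dx'\lesssim w(x)$.
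\end{lem}

\begin{proof}
The function $\ell$ is $\gtrsim$ the distance to the two curves $Y=\pm X(t)$, which are uniformly Lipschitz graphs. So $\int_{B_s}\ell^{-9/4}\lesssim s^{11/4}$ for every ball $B_s$ of radius $s$.

Put $R=\jb{\eps|x|}/\eps$. A ball about $x$ whose radius is a small multiple of $\ell(x)$ contributes $O(w(x))$. A dyadic shell about $x$ of radius $s$, with $\ell(x)\lesssim s\leq R/2$, contributes $O(s^{-1/4}\jb{\eps|x|}^{-3/2})$. A shell with $s\geq R/2$ lies in a ball of radius $O(s)$ about the origin. Decomposing that ball dyadically shows that the shell contributes $O(s^{-1/4}(\eps s)^{-3/2})$. Now sum over $s$.
\end{proof}

\subsection{The linear problem}\label{sub:inv}

Let $(\cdot,\cdot)_t$ be the $L^2$ pairing on a level set of $t$, with respect to the measure $d\mathrm{vol}/d\zeta$. Put
\[
\Theta(\xi)=\sum_\pm\chi(|Y\mp X|/|\rho|)\,\psi(\xi).
\]
This form is supported where $\ell\leq3|\rho|$. For small $\eps$, the bilinear form $(Z(\cdot),\Theta(\cdot))_t$ is uniformly positive definite. This follows from scale invariance and unique continuation, together with Lemma \ref{lem:est}(c) when $|\rho/X|$ is small.

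\begin{prop}[Linear estimate]\label{prop:linear}
Let $\eps$ be small and $m\in\cP$. For each invariant $f$ with $\|f\|_*<\infty$, there is a unique pair $(b,k)$ of finite norm, with $b$ invariant, such that
\begin{equation}\label{eq:lin}
Lb=f+Z(k),\qquad\big(b,|\nabla\zeta|^2\Theta(\xi)\big)_t=0\quad\text{for all }t,\xi .
\end{equation}
It satisfies $\|b\|+\|k\|\lesssim\|f\|_*$.
\end{prop}

\begin{proof}
We also consider \eqref{eq:lin} on domains $\Omega_n=\{h<n\}$, for $n$ large, with $b=0$ on the boundary and $k=0$ for $|t|>n$. Here $h$ is invariant and, far from the origin, homogeneous of degree one. It interpolates between $|t|$ on $\{|y|\leq2|\tau|\}$ and $\eps r$ on $\{|y|\geq4|\tau|\}$. So $\partial\Omega_n$ has curvature $O(1/r)$, and agrees with $\{t=\pm n\}$ on the support of $\Theta$.

\emph{Step 1: a formula for $k$.} Testing $Lb$ against $\varphi(\zeta)\Theta$ gives the distributional identity
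\[
\partial_\zeta^2(b,|\nabla\zeta|^2\Theta)_t=\Lambda(b)-(Lb,\Theta)_t,\qquad
\Lambda(b):=(b,L\Theta)_t+\partial_\zeta\big(b,2\nabla_{\nabla\zeta}\Theta+(\dv\nabla\zeta)\Theta\big)_t .
\]
So a solution of \eqref{eq:lin} satisfies
\begin{equation}\label{eq:k}
(Z(k),\Theta)_t=\Lambda(b)-(f,\Theta)_t .
\end{equation}
This determines $k=k(b,f)$, and shows that
\begin{equation}\label{eq:kbound}
|k(t)|\lesssim\sup\big(|b|+\ell|\nabla_Ab|+\ell^2|f|\big),
\end{equation}
where the supremum is over the support of $\Theta$ in the level set. In particular $\|k\|\lesssim\|b\|+\|f\|_*$.

\emph{Step 2: the a priori estimate.} Suppose that the estimate fails. Then there are sequences of parameters with $\eps\to0$, of paths, and of solutions on domains $\Omega_n$ or on $\R^5$, such that $\|b\|=1$ and $\|f\|_*\to0$.

We claim that for each $K$, the ratio $(|b|+\ell|\nabla_Ab|)/w$ tends to zero uniformly on $\{\ell\leq K|\rho|\}$. Take any sequence of points in this set. Rescale lengths by $|\rho|$, and divide $b$ by $w$, both evaluated at these points. Pass to a subsequence along which $|\rho/X|$ converges. We have $\eps|m'|\to0$, $\eps^2|\rho||m''|\to0$ and $\ell h_0\to0$. So the rescaled connections converge locally in $W^{1,\infty}$ to the pullback of an instanton on $\HH$. This is one of the $A_m$ if $|\rho/X|$ has a positive limit, and is one of the $A_m^1$ otherwise.

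By elliptic estimates, $b$ subconverges in $C^1_{\mathrm{loc}}$, while $k$ subconverges weak-$*$. The limiting domain is $\R\times\HH$ or a half-space bounded by a slice. In the second case, extend $b$ and $k$ by odd reflection. Lemma \ref{lem:Liouville} shows that the limit of $b$ is zero, which proves the claim.

By the claim and \eqref{eq:kbound}, we have $\|k\|\to0$. Hence \eqref{eq:F} and \eqref{eq:Z} give
\[
\ell^2|\nabla_A^*\nabla_Ab|/w\lesssim|\rho|^2\ell^{-2}\,|b|/w+o(1).
\]
The right side tends to zero uniformly: use the claim where $\ell\leq K|\rho|$, and the bound $K^{-2}$ for the first term elsewhere. Also $b$ vanishes on the boundary or at infinity. Kato's inequality, the maximum principle and Lemma \ref{lem:Newton} now give $\sup|b|/w\to0$. Interior and boundary estimates at scale $\ell$ then give $\|b\|\to0$, a contradiction.

\emph{Step 3: existence.} Fix $p>5$. On $\Omega_n$, the map $b\mapsto Lb-Z(k(b,0))$ acts from invariant forms in $W^{2,p}\cap W_0^{1,p}$ to invariant forms in $L^p$. By \eqref{eq:kbound} it is a compact perturbation of $\nabla_A^*\nabla_A$, so it has index zero.

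Suppose that $Lb=f+Z(k(b,f))$. By Step 1, the function $(b,|\nabla\zeta|^2\Theta)_t$ is affine. It vanishes at $t=\pm n$, so \eqref{eq:lin} holds. Step 2 shows that the map is injective, and therefore invertible. Letting $n\to\infty$ gives a solution on $\R^5$, which is unique by Step 2.
\end{proof}

\subsection{The nonlinear problem}\label{sub:nonlin}

\begin{prop}[Reduction]\label{prop:reduction}
For small $\eps$ and each $m\in\cP$, there are an invariant $b$ and a function $k$, with $\|b\|\lesssim\eps^2$ and $\|k\|\lesssim1$, such that
\begin{equation}\label{eq:nonlin}
f_m+Lb+Q(b)=\eps^2Z(k).
\end{equation}
The map $m\mapsto k$ is continuous from $\cP$ to $L^\infty_{\mathrm{loc}}$ with the weak-$*$ topology. If $m''=k$, then $A+b$ is gauge equivalent to a smooth Yang--Mills connection on $\R^5$.
\end{prop}

\begin{proof}
We have $\ell w\lesssim\eps^{-3/4}$. So on a ball of radius $O(\eps^2)$, the map $Q$ has Lipschitz constant $O(\eps^{5/4})$ from $\|\cdot\|$ to $\|\cdot\|_*$. By Propositions \ref{prop:error} and \ref{prop:linear}, the contraction principle gives a unique solution in such a ball that satisfies the orthogonality condition in \eqref{eq:lin}.

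If $m_i\to m$ in $\cP$, then the connections converge locally uniformly, and weak-$*$ in $W^{1,\infty}_{\mathrm{loc}}$. The forms $f_{m_i}$, $Z$ and $\Theta$ converge locally uniformly. The solutions $b_i$ subconverge in $C^1_{\mathrm{loc}}$, and the $k_i$ subconverge weak-$*$. The limit solves the problem for $m$, so continuity follows from uniqueness.

Suppose that $m''=k$. By \eqref{eq:split}, the left side of \eqref{eq:expand} vanishes. Apply $d_{A+b}^*$, which annihilates the first term, to find that $|d_A^*b|$ is subharmonic. It is $O(w/\ell)$, which tends to zero at infinity, so it vanishes. Thus $A+b$ is a locally Lipschitz Yang--Mills connection. It is smooth in local Coulomb gauges \cite{Uhl}, and the transition functions between these gauges are then smooth.
\end{proof}

\section{The reduced equation}\label{sec:reduced}

It remains to solve $m''=k$. The bound $\|k\|\lesssim1$ is too weak for this, but integrals of $k$ behave better. We estimate them for $t\leq T$ in \S\ref{sub:left} and for $t\geq T$ in \S\ref{sub:right}. The fixed point argument is in \S\ref{sub:fixed}.

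\subsection{The range $t\leq T$}\label{sub:left}

Put $\mathfrak e=k+\Gamma_m(m',m')$.

\begin{prop}[Geodesic approximation]\label{prop:left}
Fix $T$. Let $I\subset(-\infty,T]$ be an interval of length at most $\jb t/2$ that contains $t$. Then
\[
\Big|\int_I\mathfrak e\Big|\leq o(1)\,\jb t^{-3/4}\qquad\text{as }\eps\to0,
\]
uniformly in $I$ and in $m\in\cP$.
\end{prop}

\begin{proof}
In this proof constants may depend on $T$, so that $|\rho|\approx\jb t\lesssim\ell$. Fix a large $K$. Terms $o(1)$ may depend on $K$, but other constants do not. Given a unit vector $\xi_0$, define $\xi(t)$ by $g_{m(t)}(\xi,\cdot)=\langle\xi_0,\cdot\rangle$. We pair \eqref{eq:nonlin} with
\[
\Psi=\chi\big(|Y|/(K\jb t)\big)\,\psi(\xi).
\]
On the support of $\Psi$, the metric in the coordinates $(\zeta,Y)$ converges to the standard one at scale $\jb t$. Since $|k|\lesssim\jb t^{-7/4}$,
\[
(Z(k),\Psi)_t=\langle k,\xi_0\rangle+\big(O(K^{-2})+o(1)\big)\jb t^{-7/4},\qquad(Q(b),\Psi)_t=O(\eps^4\jb t^{-5/2}).
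\]

Green's formula gives $(Lb,\Psi)_t=(b,L\Psi)_t+\eps\,\partial_tH$, where $|H|\lesssim\eps^2\jb t^{-3/4}$. Since $D\psi=0$ and $\eps^2|\rho||m''|\lesssim\eps$, the form $L\Psi$ is $o(1)\jb t^{-4}$, apart from a cutoff term $O(|\rho|\ell^{-5})$ supported where $\ell\approx K\jb t$. Hence
\[
(b,L\Psi)_t=\eps^2\big(O(K^{-5/4})+o(1)\big)\jb t^{-7/4}.
\]

It remains to treat $f_m$. The form $a_0$ contributes $o(\eps^2)$, and only for $0\leq t\leq T$, so we may discard it. As a function of $(\tau,y)$, the difference $(t,Y)-(\tau,y)$ is $\eps^2$ times a map that is smooth up to $\eps=0$, and it is homogeneous for $|\tau|\geq2$. So \eqref{eq:B0} and \eqref{eq:BB0} give
\[
\eps^{-2}f_m\longrightarrow-\nabla_{m'}\psi(m')+\mathcal J\alpha ,
\]
where $\mathcal J$ is the linearized Yang--Mills operator of $A_m$, and $\alpha=\lim\eps^{-2}(B-B_0)=O(1/\ell)$. After rescaling by $\jb t$, the convergence is uniform, and so is that of the derivative with respect to $m'$.

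Move $\mathcal J$ onto $\Psi$, and use $\mathcal J\psi=0$ and Lemma \ref{lem:modes}(c). We find that
\[
\eps^{-2}(f_m,\Psi)_t+\langle\Gamma_m(m',m'),\xi_0\rangle
\]
and its derivative with respect to $m'$ are $(O(K^{-2})+o(1))\jb t^{-1}$. For $t\leq-3$, this expression vanishes when $m'=m/t$, by \eqref{eq:exact} and Lemma \ref{lem:modes}(c). By \eqref{eq:minus}, it is therefore $(O(K^{-2})+o(1))\jb t^{-7/4}$ for all $t\leq T$.

Integrate the paired equation over $I$. Then let $\eps\to0$, and finally $K\to\infty$.
\end{proof}

\subsection{The range $t\geq T$}\label{sub:right}

Constants are now independent of $T$ and $\eta$ again. In the next estimate, the term of critical decay is a small multiple of $|\rho|/t$. This is what keeps the size of the instantons from reaching zero.

\begin{prop}[Drift estimate]\label{prop:right}
For $t\geq T$ and every interval $I\subset[t,2t]$,
\[
\Big|\int_Ik\Big|\lesssim t^{-5/4}+(\eta^2+\eps^2)\frac{|\rho(t)|}t .
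\]
\end{prop}

\begin{proof}
We write $t^{a+}$ for $t^a$ times a bounded number of factors $t^\eta$ and $\log t$. For small $\eta$ this is $O(t^{a+1/4})$. Put $u=m'-e$, so that $|u|\leq\eta|\rho|/t$. Use the Euclidean coordinates $(\zeta,Y-t)$ near $S_+$, and the identification of Lemma \ref{lem:est}(c). For a constant unit vector $\xi$, let
\[
\Psi=\chi(10|Y-t|/t)\,\psi^1(\xi).
\]
On its support, $\ell\lesssim t$ and $A=B+a_0$. By \eqref{eq:split}, equation \eqref{eq:nonlin} reads
\begin{equation}\label{eq:right}
\eps^2Z(k-m'')=d_B^*F_B+\big(\mathcal J_Ba_0+Q'(a_0)\big)+\big(Lb+Q(b)\big),
\end{equation}
where $\mathcal J_B$ is the linearized Yang--Mills operator at $B$, and $Q'$ has the same form as $Q$. We pair each term with $\Psi$.

\emph{The left side.} We have $|k-m''|\lesssim t^{-1+}$. By Lemma \ref{lem:est}(c) and the description of $Z$ following \eqref{eq:Z},
\begin{equation}\label{eq:r1}
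(Z(k-m''),\Psi)_t=g^1(k-m'',\xi)+O(t^{-3+}).
\end{equation}

\emph{The term $d_B^*F_B$.} We use \eqref{eq:E}. Lemma \ref{lem:est} gives
\[
\mathcal E=\psi^1(u)+O(|\rho|^2t^{-2}\ell^{-2}),\qquad|\nabla_t\Psi|\lesssim|u|\ell^{-3}+|\rho|^3t^{-2}\ell^{-4}+|\rho|t^{-4}.
\]
Hence $(\mathcal E,\Psi)_t=g^1(u,\xi)+O(t^{-2+})$ and $|(\mathcal E,\nabla_t\Psi)_t|\lesssim|u|^2/|\rho|+t^{-3+}$. Since $g^1$ has constant coefficients, integration by parts gives
\begin{equation}\label{eq:r2}
\eps^{-2}\int_I(d_B^*F_B,\Psi)=-\int_Ig^1(m'',\xi)+O\big(\eta^2|\rho|/t+t^{-2+}\big).
\end{equation}

\emph{The remaining terms.} Let $(\mathcal L,a,h)$ be either $(\mathcal J_B,a_0,h_0)$ or $(L,b,\eps^2w)$. In both cases $|a|+\ell|\nabla a|\lesssim h\lesssim1/t$. Let $M$ be the integral of $h|\rho|\ell^{-4}$ over the support of $\Psi$ in a slice. In the two cases respectively,
\[
M\lesssim\eps^4\big(|\rho|/t+t^{-2+}\big)\qquad\text{and}\qquad M\lesssim\eps^2t^{-3/2+}.
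\]
The nonlinear terms are $O(h^2/\ell)$, so their pairing with $\Psi$ is $O(M/t)$.

Both $A$ and $B$ differ from the pullback of $\bA^1$ by a form that is $O(1/t)$, and whose derivative along the slice is $O(1/(t\ell))$. For both connections,
\begin{equation}\label{eq:slow}
|\iota_{\partial_\zeta}F|\lesssim\frac1{t\ell},\qquad|\nabla_\zeta\Psi|\lesssim\frac{|\rho|}{t\ell^3}.
\end{equation}
Let $\mathcal L_0$ be the four-dimensional version of $\mathcal L$ on the slice. The corresponding operator for $A^1_m$ annihilates $\psi^1$, and the cutoff varies at scale $t$. So $|\mathcal L_0\Psi|\lesssim|\rho|/(t\ell^4)$. Since $\Psi$ has no $d\zeta$-component, integration by parts gives
\[
(\mathcal La,\Psi)_t=\partial_\zeta H+(a,\mathcal L_0\Psi)_t+O\Big(\int|\nabla a||\nabla_\zeta\Psi|+|\iota_{\partial_\zeta}F||a||\Psi|\Big)=\eps\,\partial_tH+O(M/t),
\]
where $|H|\lesssim\int|\nabla a||\Psi|\lesssim M$.

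Thus the two brackets in \eqref{eq:right} contribute $\eps^2O(\eps^2|\rho|/t+t^{-3/2+})$ after integration over $I$. The terms involving $m''$ in \eqref{eq:r1} and \eqref{eq:r2} cancel, and the result follows.
\end{proof}

\subsection{Existence of the path}\label{sub:fixed}

\begin{thm}[Solution of the reduced equation]\label{thm:path}
For suitable $\delta,\eta,T$ and all sufficiently small $\eps$, there is an $m\in\cP$ with $m''=k$.
\end{thm}

\begin{proof}
We define a map $m\mapsto(\widehat m|_{(-\infty,T]},\widehat p)$ and show that it preserves $\cP$. For $t\geq T$, put
\[
\widehat p(t)=-\frac t{|\rho(t)|}\int_t^\infty k .
\]
Sum Proposition \ref{prop:right} over dyadic intervals, using $|\rho(2^at)|\leq2^{a\eta}|\rho(t)|$. This gives $|\widehat p|\lesssim T^{-1/4+\eta}+\eta^2+\eps^2$, which is $O(\eta^2)$ for $T$ large and $\eps$ small. So $|\widehat p|\leq\eta$. Since $\|k\|\lesssim1$, we also have $|\widehat p\,'|\lesssim T^{-1/4}$. Thus (P2) holds.

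For $t\leq T$, let $\widehat m$ solve
\[
\widehat m''+\Gamma_{\widehat m}(\widehat m',\widehat m')=\mathfrak e,\qquad\widehat m(T)=\gamma(T),\qquad\widehat m'(T)=e+|\rho(T)|\,\widehat p(T)/T .
\]
Put $\xi=\widehat m-\gamma$ and $\mu=\jb{t_+}|\xi'|+\jb{t_-}^{-1/4}|\xi-t\xi'|$. Then $\mu(T)\lesssim\eta^2+1/T\lesssim\eta^2$. By Lemma \ref{lem:modes}(c), we have $\Gamma_{\widehat m}(\widehat m',\widehat m')=\Gamma_{\widehat m}(n,n)$, where
\[
n=\widehat m'-\frac{t\,\widehat m}{\jb t^2}=\frac{\widehat m'-t(\widehat m-t\widehat m')}{\jb t^2},
\]
and similarly for $\gamma$. As long as $\mu\leq\delta$, we have $|n|\lesssim\jb{t_-}^{1/4}/\jb t$, and it follows that
\[
|\xi''-\mathfrak e|\lesssim\jb{t_-}^{1/2}\jb t^{-3}\mu .
\]
Applying Proposition \ref{prop:left} on dyadic intervals, with an integration by parts for the second integral, gives
\[
\int_t^T\mathfrak e=o(1),\qquad\int_t^Ts\,\mathfrak e(s)\,ds=o(1)\jb{t_-}^{1/4}.
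\]
Since $(\xi-t\xi')'=-t\xi''$, we obtain
\[
\mu(t)\lesssim\eta^2+o(1)+\int_t^T\jb s^{-3/2}\mu(s)\,ds .
\]
By Gr\"onwall's inequality, $\mu\lesssim\eta^2+o(1)$, which is less than $\delta$ by our choices. So $\widehat m$ exists on all of $(-\infty,T]$. Its equation gives $|\widehat m''|\lesssim1/\jb t$, and (P1) holds.

Both $\widehat p$ and $\widehat m$ depend on $k$ only through its integrals, and $k$ has a uniform integrable bound. So the map is continuous, by Proposition \ref{prop:reduction}. It has a fixed point by the Schauder--Tychonoff theorem. At a fixed point, $m''=k$ on both sides of $T$.
\end{proof}

\section{The blow-down}\label{sec:blowdown}

We can now prove the results of the introduction. From here on $\eps$ is fixed, and constants may depend on it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $m$ from Theorem \ref{thm:path}. By Proposition \ref{prop:reduction}, $\mathcal A=A+b$ is a smooth Yang--Mills connection in a suitable gauge. Put $C=C_v$.

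Fix a small $\theta>0$. Let $N_\theta$ be the union of the two regions $\{t\geq T,\ |Y\mp t|\leq\theta t\}$, which are truncated cones about $S_\pm$. Outside $N_\theta$, and for $r$ large, $\ell$ is comparable to $r$, with constants depending on $\theta$. Use \eqref{eq:minus} and \eqref{eq:exact} for $z<0$, Lemma \ref{lem:est}(a) for $z>0$, and the bound on $b$. They show that, under a suitable identification of the bundles,
\[
r|\mathcal A-C|+r^2|F_{\mathcal A}-F_C|=O(r^{-3/4})\qquad\text{outside }N_\theta .
\]
So the connections $\mathcal A_\lambda$ and their curvatures converge to those of $C$, locally uniformly on $\R^5-S$. By elliptic regularity, the convergence is smooth modulo gauge.

Inside the component of $N_\theta$ about $S_+$, Lemma \ref{lem:est}(c), \eqref{eq:Cv} and \eqref{eq:slow} give
\[
F_{\mathcal A}=F_{A^1_{m(t)}}+O\Big(\frac1{t\ell}+\frac w\ell\Big).
\]
The first term is the curvature of a charge one instanton on the slice normal to $S_+$. Its size, and the distance of its center from $S_+$, are $O(t^\eta)=o(t)$. The $L^2$ norm of the second term on the slice is $O(\theta)+o(1)$. The same holds about $S_-$ by symmetry.

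These two estimates show that $\int_{B_R}|F_{\mathcal A}|^2\lesssim R$. In particular, no energy concentrates at the origin under rescaling. Letting $\lambda\to\infty$ and then $\theta\to0$ proves (a).

An instanton on a $4$-plane satisfies $\langle\iota_{\partial_a}F,\iota_{\partial_b}F\rangle=\frac12|F|^2\delta_{ab}$ along that plane. So, for an instanton on a normal slice, the integrand of \eqref{eq:stat} is $|F|^2\dv_SV$. The same estimates let us pass to the limit in $\mathcal S_{\mathcal A_\lambda}(V)=0$, which gives
\[
\mathcal S_C(V)+8\pi^2\int_S\dv_SV\,d\mathcal H^1=0 .
\]
The unit tangent vectors of $S_+$ and $S_-$ sum to $2\partial_z/\sqrt{1+\eps^2}$. So the integral equals $-2\langle V(0),\partial_z\rangle/\sqrt{1+\eps^2}$, which proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
There is a homomorphism $\SU(2)\to G$ with finite kernel. It takes Yang--Mills connections to Yang--Mills connections, and multiplies the energy density by a positive constant. Apply it to $\mathcal A_\lambda$ for $\lambda=1,2,\dots$, pull back to $\R^5\times\R^{n-5}$, and restrict to $B^n$. The energies are bounded, and the blow-up locus is $(S\times\R^{n-5})\cap B^n$ with constant multiplicity.

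Let $V=\varphi\,\partial_z$, where $\varphi\geq0$ has compact support in $B^n$ and $\varphi(0)>0$. By Theorem \ref{thm:main}(b) and Fubini's theorem, the first variations of the limit and of the blow-up locus along $V$ are non-zero multiples of $\int_{\{0\}\times\R^{n-5}}\varphi$. So neither is stationary.
\end{proof}

\end{document}
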